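\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pr}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{Blocks for affine Kac--Moody groups in non-critical characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the blocks of integrable representations of untwisted affine Kac--Moody groups at every level and in every non-critical characteristic $p$. The answer depends on whether $p$ splits completely in an explicit number field.
\end{abstract}
\maketitle

\section*{Introduction}

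Finding the blocks of a category of modular representations is usually the first step towards its decomposition numbers. For semisimple algebraic groups this was done in two stages. The linkage principle, proved in full by Andersen in \cite{and}, confines each block to one orbit of the affine Weyl group. Donkin showed in \cite{don} how these orbits divide into blocks.

Much less is known for affine Kac--Moody groups. De Concini, Kac and Kazhdan proved in \cite{dkk} that in types $A,D,E$ the basic representation stays irreducible modulo $p$ exactly when $p$ does not divide the determinant of the finite Cartan matrix. Further results at level one are in \cite{cj,bk}. Mathieu showed in \cite{mat96} that the Steinberg modules are reducible. The work closest to ours is that of Lai \cite{lai}, who conjectured a strong linkage principle and found many reducible Weyl modules of higher level. He remarked that a criterion for irreducibility appears too subtle to formulate. See also \cite{dl} for related work on the Harish-Chandra center. To our knowledge, no description of the blocks beyond level one has appeared.

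In this paper we give such a description. Let $\mathfrak g$ be a simple complex Lie algebra of rank $r$ with root system $\Phi$, Weyl vector $\bar\rho$, dual Coxeter number $h^\vee$, and root and weight lattices $Q\subseteq P$. Long roots have square length $2$ and short roots have square length $2/m$, with $m=1$ in types $A,D,E$. Let $\widehat G$ be the corresponding untwisted affine Kac--Moody group over an algebraically closed field $K$ of characteristic $p>0$. It has Weyl group $W$, root lattice $\widehat Q=Q\oplus\Z\delta$ and set of dominant weights $X^+$. The dot action is written $w.\lambda$, and the block of $\lambda\in X^+$ is denoted by $B(\lambda)$.

Fix a level $\ell\geq0$ and put
\[\kappa=\ell+h^\vee,\qquad \Theta=\prod_{\alpha\in\Phi^+}4\sin^2\frac{\pi(\bar\rho,\alpha)}{\kappa}.\]
We call $p$ \emph{non-critical} if $p\nmid m\kappa$. A non-critical $p$ is \emph{split} if it splits completely in $\Q(\Theta)$. Equivalently, the product $\Theta$ does not change when $\bar\rho$ is replaced by $p\bar\rho$.

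\begin{theo}\label{main}
Let $\lambda\in X^+$ have level $\ell$ and let $p$ be non-critical. Put $D=\Z\delta$ if $p$ divides $|P/Q|$, and $D=0$ otherwise.
\begin{enumerate}
\item If $p$ is split, then $B(\lambda)=\lambda+D$.
\item If $p$ is not split, then $B(\lambda)=(W.\lambda+p\widehat Q+D)\cap X^+$, with one exception. If $\mathfrak g=E_7$, $\ell=2$ and the finite part of $\lambda$ lies in $Q$, then this set is a union of two blocks. They consist of the weights with finite part in $\{0,\varpi_6\}$ and in $\{\varpi_1,2\varpi_7\}$, in the numbering of Bourbaki.
\end{enumerate}
\end{theo}

We also show that for non-critical $p$ the Weyl modules of level $\ell$ are all irreducible if $p$ is split and $D=0$, and are all reducible otherwise. For example, if $\mathfrak g=\mathfrak{sl}_2$ and $p\nmid 2(\ell+2)$, they are irreducible if and only if $p\equiv\pm1\pmod{\ell+2}$. In characteristic zero the category is semisimple (\cite{kac}, Theorem 10.7). Thus at a fixed level, large characteristic need not resemble characteristic zero. For the finitely many primes dividing $m\kappa$ we obtain a description of blocks by chains, but no closed formula.

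Our real and imaginary links have analogues in the treatment of $GL(m|n)$ by Marko and Zubkov \cite{mz}, which builds on that of Doty \cite{doty}. They cut a link into rank one steps of two kinds: reflections in non-isotropic roots, and shifts by an isotropic root $\alpha$ with $p\mid(\lambda+\rho,\alpha)$. They find these steps in modules of Verma type, carry them over to Weyl modules, and replace non-dominant weights by dominant companions. For us the isotropic root is $\delta$, and a Heisenberg algebra takes the place of $GL(1|1)$.

Our setting differs in two ways. Since $W$ has no longest element, we record the rank one steps by determinants instead of a finite chain of homomorphisms. More seriously, at a fixed level a weight cannot be pushed away from the walls, so companions of different steps collide and cancel. We control this cancellation by showing that the net multiplicities are Fourier coefficients of a matrix-valued Eisenstein series. Its constant term is the logarithm of the squared Steinberg character in the fusion ring.

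In the first section we reduce the problem to determinants of contravariant forms. The second section contains the vanishing theorem needed to pass from Verma modules to Weyl modules. In the third section we derive the real and imaginary links. The fourth section deals with the fusion ring and the fifth with the Eisenstein series. The blocks are found in the sixth section.

\section{Integrable modules and their blocks}

In this section we fix notation and give a numerical description of blocks.

Put $m_\alpha=2/(\alpha,\alpha)$, $\alpha^\vee=m_\alpha\alpha$ and $\kappa_\alpha=m_\alpha\kappa$. The coroots span a lattice $Q^\vee\subseteq Q$ whose index is a power of $m$, and $W=W_0\ltimes Q^\vee$, where $W_0$ is the Weyl group of $\mathfrak g$. The weight lattice is $X=P\oplus\Z\Lambda_0\oplus\Z\delta$, the finite part of $\lambda\in X$ is $\bar\lambda\in P$, and $\rho=\bar\rho+h^\vee\Lambda_0$.

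Let $U_\Z$ be the Garland integral form \cite{gar,mit}, with positive and negative parts $U_\Z^\pm$, and let $U_A=A\otimes U_\Z$. All $U_A$-modules are $X$-graded weight modules with finitely generated weight spaces, whose weights are bounded above by finitely many weights. The contravariant dual of $E$ is $E^\vee$. A $\widehat G$-module is a $U_K$-module in which each vector is killed by all but finitely many divided powers $e_i^{(n)},f_i^{(n)}$ of the Chevalley generators.

For $\lambda\in X^+$, let $V_\Z(\lambda)$ be the lattice generated by a highest weight vector of the irreducible module in characteristic zero. By the theory of global bases \cite{kas91}, it is the quotient of $U_\Z^-$ by the left ideal generated by the $f_i^{(n)}$ with $n>\langle\lambda,\alpha_i^\vee\rangle$. Hence the Weyl module $V(\lambda)=K\otimes V_\Z(\lambda)$ is the universal $\widehat G$-module of highest weight $\lambda$. Let $L(\lambda)$ be its irreducible quotient, $\chi(\lambda)$ its character, and $H^0(\lambda)=V(\lambda)^\vee$.

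These modules may have infinite length, so multiplicities are defined by local composition series \cite{dgk}. The \emph{blocks} form the finest partition of $X^+$ such that every $\widehat G$-module is a direct sum of submodules, each having all its composition factors in a single part.

Normalize the contravariant form on $V_\Z(\lambda)$ so that the generator has norm one, and let $\det_\nu$ be its determinant on the weight space $\nu$. Let $v_p$ be the $p$-adic valuation. The sum of the characters of the proper terms of the Jantzen filtration (\cite{jan}, II.8.18) is
\[J(\lambda)=\sum_\nu v_p({\det}_\nu)e^\nu=\sum_{\mu\in X^+,\ \mu<\lambda}c(\lambda,\mu)\chi(\mu).\]
The second equality defines the integers $c(\lambda,\mu)$. The irreducible characters occurring in $J(\lambda)$ are exactly those of the composition factors of $\mathrm{rad}\,V(\lambda)$.

\begin{lm}\label{numerical}
The blocks are the classes of the equivalence relation generated by $c(\lambda,\mu)\neq0$.
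\end{lm}
\begin{proof}
Let $\sim$ be generated by $[V(\lambda):L(\mu)]\neq0$. Since $V(\lambda)$ is indecomposable, each $\sim$-class lies in a block.

For the converse we argue as in \cite{dgk}. Every module has an ascending filtration by quotients of Weyl modules. So it suffices to show that $\mathrm{Ext}^1(H,E)=0$ when $H$ is a quotient of $V(\lambda)$ and $E$ has no composition factor in the class of $\lambda$. No submodule of $V(\lambda)$ maps non-trivially to $E$, so we may take $H=V(\lambda)$. By universality the claim holds if no weight of $E$ exceeds $\lambda$. A local composition series now reduces it to $E=L(\nu)$ with $\nu>\lambda$. In that case the group equals $\mathrm{Ext}^1(L(\nu),H^0(\lambda))$, which is a quotient of $\mathrm{Hom}(\mathrm{rad}\,V(\nu),H^0(\lambda))=0$.

By unitriangularity, an irreducible character is a combination of Weyl characters from its own class. Therefore $c(\lambda,\mu)\neq0$ implies $\lambda\sim\mu$. Conversely, a composition factor $L(\mu)$ of $\mathrm{rad}\,V(\lambda)$ occurs in some $V(\nu)$ with $c(\lambda,\nu)\neq0$, and we use induction on $\lambda-\mu$.
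\end{proof}

\section{Cohomology of the pro-unipotent radical}

This section is auxiliary. We use the Cousin complex of Kempf \cite{kempf}, in the way Kumar did in characteristic zero \cite{kum}, and then a weight argument of the kind found in \cite{tel}.

Let $T$ be the torus with character group $X$, and let $N$ be the pro-unipotent group whose coordinate ring is the graded dual of $U_K^+$. For $w\in W$ let $I_w$ be the set of positive roots made negative by $w^{-1}$. Let $N_w^\pm$ be the unipotent group of dimension $l(w)$ with roots $\pm I_w$. We recall the following properties of the thick flag scheme $\mathbf X$ \cite{kas89,kato} and of the finite-dimensional Schubert varieties \cite{mat88,mat89}.
\begin{enumerate}
\item[(a)] $\mathbf X$ is the disjoint union of the $N$-orbits $C^w\simeq N/N_w^+$ of $T$-fixed points $x_w$, and the union of the orbits with $l(w)\leq n$ is open. Each $C^w$ is affine, and the action map $N_w^-\times C^w\to\mathbf X$ is an open embedding.
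\item[(b)] For $\lambda\in X^+$ there is an equivariant line bundle $\mathcal O(\lambda)$ with space of sections $H^0(\lambda)$. Its fibre at $x_w$ has weight $w\lambda$.
\item[(c)] The Schubert varieties $X_v=\overline{N_v^-x_v}$ are stable under all $N_w^-$. They form a directed family whose union is schematically dense in $\mathbf X$, and $H^i(X_v,\mathcal O(\lambda))=0$ for $i>0$.
\end{enumerate}

\begin{pr}\label{vanishing}
If $\lambda,\mu\in X^+$ are distinct, then $H^i(N,H^0(\lambda))_\mu=0$ for all $i$.
\end{pr}
\begin{proof}
By (a), the local cohomology of $\mathcal O(\lambda)$ along $C^w$ is concentrated in degree $l(w)$. As a $T$-module it equals
\[\mathcal K_w=H^{l(w)}_{\{1\}}(N_w^-,\mathcal O)\otimes\Gamma(C^w,\mathcal O(\lambda)).\]
We get a Cousin complex of rational $TN$-modules $\mathcal K^n=\bigoplus_{l(w)=n}\mathcal K_w$ with $H^0(\mathcal K)=H^0(\lambda)$. Each $\mathcal K_w$ has finite-dimensional weight spaces and highest weight $w.\lambda$, so each weight space of $\mathcal K$ is finite-dimensional.

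The variety $X_v$ meets $N_w^-\times C^w$ in $N_w^-\times(C^w\cap X_v)$. Therefore $H^*(X_v,\mathcal O(\lambda))$ is computed by the quotient of $\mathcal K$ in which $C^w$ is replaced by $C^w\cap X_v$. By density, the quotient map is an isomorphism in any given weight once $v$ is large. It follows from (c) that $\mathcal K$ is a resolution of $H^0(\lambda)$.

It remains to prove that $H^*(N,\mathcal K_w)_\mu=0$. Filter $\mathcal K_w$ by the annihilators of the powers of the ideal of $C^w$. The factors are spaces of sections of equivariant vector bundles on $N/N_w^+$, whose fibres at $x_w$ have weights in $w.\lambda-\mathbb N I_w$. By Shapiro's lemma, the weights of $H^*(N,\mathcal K_w)$ lie in the same set. If $\mu$ were one of them, then $\mu\leq w.\lambda\leq\lambda$ and $\lambda\leq w^{-1}.\mu\leq\mu$, which is impossible.
\end{proof}

\section{Real and imaginary linkage}

We now find the rank one steps in Verma modules and transfer them to Weyl modules. Here $p$ is arbitrary.

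Let $M(\xi)$ be the Verma module, $\mathcal P$ the Kostant partition function, and $R=(\sum_\eta\mathcal P(\eta)e^{-\eta})^{-1}$. Let $\Delta_\eta(\xi)$ be the determinant of the contravariant form of $M(\xi)$ in a basis of $(U_\Z^-)_{-\eta}$. Write $d(k)$ for the number of divisors of $k$. For $\gamma\in\widehat Q$ define a polynomial in $\xi$ by
\[F_\gamma(\xi)=\begin{cases}
(\langle\xi+\rho,\beta^\vee\rangle-n)/n&\text{if }\gamma=n\beta,\ \beta\text{ a positive real root},\ n\geq1,\\
\big(|P/Q^\vee|\,(\xi+\rho,\delta)^r\big)^{d(k)}&\text{if }\gamma=k\delta,\ k\geq1,\\
1&\text{otherwise.}\end{cases}\]

\begin{lm}\label{verma}
We have $\Delta_\eta=\pm\prod_\gamma F_\gamma^{\mathcal P(\eta-\gamma)}$.
\end{lm}
\begin{proof}
By the Kac--Kazhdan formula \cite{kk} the two sides are proportional, so we compare leading terms. The pairing of PBW monomials of degrees $a$ and $b$ has degree at most $\min(a,b)$ in $\xi$. Hence the leading term of $\Delta_\eta$ is the determinant of the form induced on the symmetric algebra of the negative root spaces by $(y,y')\mapsto\xi([y^*,y'])$, where $*$ is the Chevalley anti-involution.

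By \cite{gar,mit}, the lattice $U_\Z^-$ is an ordered tensor product of divided power algebras, one for each real root, and of the $r$-th tensor power of the ring of symmetric functions. In the last factor, $\alpha_i^\vee\otimes t^{-j}$ is the $j$-th power sum of the $i$-th copy.

For a real root, $f_\beta^{(k)}$ has norm $\prod_{n\leq k}\langle\xi,\beta^\vee\rangle/n$, and $k\geq n$ holds for exactly $\mathcal P(\eta-n\beta)$ basis elements. On the imaginary factor the form is the unimodular Hall form composed with an algebra endomorphism. This endomorphism acts on each $r$-tuple of $j$-th power sums by the matrix $(\xi,\delta)((\alpha_i^\vee,\alpha_k^\vee))_{i,k}$, of determinant $|P/Q^\vee|(\xi,\delta)^r$. That determinant enters with exponent $\sum_{j,n\geq1}\mathcal P(\eta-nj\delta)$, the total degree of the PBW monomials in the variables of one copy (cf. \cite{dkk,bk}).
\end{proof}

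The use of torsion Euler characteristics in the next proof is suggested by \cite{ak}.

\begin{lm}\label{transfer}
If $\lambda,\mu\in X^+$ are distinct, then
\[c(\lambda,\mu)=\sum_{w\in W}(-1)^{l(w)}v_p\big(F_{w.\lambda-\mu}(w.\lambda)\big).\]
\end{lm}
\begin{proof}
Let $A=\Z_{(p)}$. For a $U_A$-module $E$, let $\mathcal B(E)$ be the part of weight $\mu$ of the normalized bar complex computing $\mathrm{Tor}^{U_A^-}(A,E)$. It is a bounded complex of finitely generated $A$-modules, and the functor $\mathcal B$ is exact. When the homology of $\mathcal B(E)$ is finite, let $t(E)$ be the alternating sum of its lengths. If $E$ is torsion, then $t(E)$ is the coefficient of $e^\mu$ in $R\sum_\nu\mathrm{length}(E_\nu)e^\nu$.

Consider the $U_\Q$-modules all of whose composition factors have highest weights in $W.\lambda$. They include the $M(w.\lambda)$, by \cite{kk}. Their bar complexes are exact in weight $\mu$. Indeed, this is clear for $M(w.\lambda)$ and for modules without weights $\geq\mu$, and the general case follows by induction on the highest weight and local composition series.

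For a $U_A$-lattice $E$ in such a module put
\[\tilde t(E)=t(E)+t(E^\vee).\]
If $E'\subseteq E$ is another lattice, then $E/E'$ and $E'^\vee/E^\vee$ have the same lengths in all weights, whence $\tilde t(E')=\tilde t(E)$. So $\tilde t$ depends only on $\Q\otimes E$. It is additive and vanishes on modules without weights $\geq\mu$. The Weyl--Kac formula therefore gives
\[\tilde t(V_A(\lambda))=\sum_w(-1)^{l(w)}\tilde t(M_A(w.\lambda)).\]

The dual of $K\otimes\mathcal B(V_A(\lambda))$ computes $H^*(N,H^0(\lambda))_\mu$. By Proposition \ref{vanishing}, $\mathcal B(V_A(\lambda))$ is exact. Hence the left side equals $t(V_A(\lambda)^\vee/V_A(\lambda))$. This is the coefficient of $e^\mu$ in $RJ(\lambda)$, that is, $c(\lambda,\mu)$.

For the right side, fix $\gamma\neq0$ and let $\xi$ vary, with $\mu=\xi-\gamma$. The complex $\mathcal B(M_A(\xi))$ is exact, because $M_A(\xi)$ is free over $U_A^-$. The complex $\mathcal B(M_A(\xi)^\vee)$ has fixed terms and differentials polynomial in $\xi$. Its determinant, in the sense of \cite{gkz}, Appendix A, is a rational function of $\xi$. At every integral $\xi$ where the complex is rationally exact, this function is regular and non-zero, and its valuation is $t(M_A(\xi)^\vee)$. For generic $\xi$ the contravariant form identifies the two complexes over $\Q$, so by Lemma \ref{verma} the function is $\pm F_\gamma$. Now take $\xi=w.\lambda$.
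\end{proof}

For any $\nu\in X$ of level $\ell$, define $\chi(\nu)$ by the Weyl--Kac formula. If some $w.\nu$ is dominant, we call it the \emph{companion} of $\nu$, and then $\chi(\nu)=(-1)^{l(w)}\chi(w.\nu)$. Otherwise $\chi(\nu)=0$. The first term below has the form of Jantzen's sum formula (\cite{jan}, II.8.19).

\begin{pr}\label{sum}
For $\lambda\in X^+$ of level $\ell$,
\[J(\lambda)=\sum_\beta\ \sum_{\substack{n,n'\geq1\\ n+n'=\langle\lambda+\rho,\beta^\vee\rangle}}v_p(n')\chi(\lambda-n\beta)+v_p(|P/\kappa Q^\vee|)\sum_{k\geq1}d(k)\chi(\lambda-k\delta),\]
where $\beta$ runs over the positive real roots.
\end{pr}
\begin{proof}
We apply Lemma \ref{transfer}. The equality $w.\lambda-\mu=k\delta$ forces $w=1$, and this gives the second term.

Suppose $w.\lambda-\mu=n\beta'$ for a positive real root $\beta'$. Put $\beta=w^{-1}\beta'$ and $n'=\langle\lambda+\rho,\beta^\vee\rangle-n$. Then $n'-n=\langle\mu+\rho,\beta'^\vee\rangle>0$. Thus $\beta$ is positive and $\mu$ is the companion of $\lambda-n\beta$. Reversing the argument, every pair $(\beta,n)$ with $0<n<n'$ and companion $\mu$ arises exactly once. It contributes $(v_p(n')-v_p(n))\chi(\lambda-n\beta)$. It remains to use $\chi(\lambda-n'\beta)=-\chi(\lambda-n\beta)$.
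\end{proof}

By Lemma \ref{numerical}, the blocks are generated by the links in Proposition \ref{sum} that survive cancellation. The remaining sections decide what these generate when $p$ is non-critical.

\section{Steinberg characters in the fusion ring}

Write $\ee(z)=\exp(2\pi iz)$. Let $\cF$ be the space of $W_0$-anti-invariants in the group algebra $\mathbb C[P/\kappa Q^\vee]$. For $x\in P$ put $[x]=\sum_{w\in W_0}(-1)^{l(w)}e^{wx}\in\cF$. Let $\cA$ be the set of all $\bar\lambda+\bar\rho$ with $\lambda\in X^+$ of level $\ell$. The $[x]$ with $x\in\cA$ form an orthonormal basis of $\cF$, after rescaling the standard inner product. Any $[x]$ is zero if $\kappa_\alpha$ divides $\langle x,\alpha^\vee\rangle$ for some $\alpha$, and is a basis vector up to sign otherwise. Reflection in $\alpha$ gives
\begin{equation}\label{skew}
[x-n\alpha]=-[x-n'\alpha]\quad\text{if}\quad n+n'\equiv\langle x,\alpha^\vee\rangle\pmod{\kappa_\alpha}.
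\end{equation}

The map $\phi\mapsto\phi[\bar\rho]$ presents $\cF$ as a quotient of the character ring of $\mathfrak g$. This is the \emph{fusion ring}, the Grothendieck ring of a modular category (\cite{bak}, \S3.3). Its structure constants are non-negative. The substitution $e^\nu\mapsto\ee((\nu,\bar\rho)/\kappa)$ in characters induces a homomorphism $\dim_q$, which is at least $1$ on the basis.

A \emph{class} is a non-empty intersection of $\cA$ with a coset of $Q$, except that for $E_7$ at level $2$ we divide the coset of $\bar\rho$ into the two parts named in Theorem \ref{main}. For a class $\cC$, let $\cF_\cC$ be its span and put $\mathbf d_\cC=\sum_{x\in\cC}\dim_q[x]\cdot[x]$.

Fix a positive integer $u$ prime to $m\kappa$. Choose $u'$ prime to $2|P/\kappa Q^\vee|$ with $uu'\equiv1\pmod{m\kappa}$, and put $\psi(z)=\ee(u'z/\kappa)$. For $\xi,\eta\in P$ consider the following unitary operators of the Weil representation on $\mathbb C[P/\kappa Q^\vee]$:
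\[O_{\xi,\eta}e^x=\psi((\eta,x+\xi/2))e^{x+\xi},\qquad \mathsf Te^x=\psi((x,x)/2)e^x,\]
\[\mathsf Se^x=|P/\kappa Q^\vee|^{-1/2}\sum_y\psi((x,y))e^y.\]
Both $\mathsf S$ and $\mathsf T$ commute with $W_0$. Direct substitution gives $\mathsf SO_{\xi,\eta}\mathsf S^{-1}=O_{-\eta,\xi}$ and $\mathsf TO_{\xi,\eta}\mathsf T^{-1}=O_{\xi,\xi+\eta}$.

For $(a,b)\in\Z^2$, the Hermitian operator $Z(a,b)=\sum_{\alpha\in\Phi}O_{a\alpha,b\alpha}$ acts on $\cF$ by
\begin{equation}\label{Z}
Z(a,b)[x]=\sum_{\alpha\in\Phi}\ee\big(u'b(\langle x,\alpha^\vee\rangle+a)/\kappa_\alpha\big)[x+a\alpha].
\end{equation}
It depends only on $(a,b)$ modulo $m\kappa$. Put $h(v)=Z(v)-Z(uv)$ for $v\in\Z^2$. For each $g\in SL_2(\Z)$ there is a word $\omega_g$ in $\mathsf S^{\pm1},\mathsf T^{\pm1}$ such that
\begin{equation}\label{weil}
\omega_gh(v)\omega_g^{-1}=h(vg).
\end{equation}

Let $St_u$ be the irreducible character of $\mathfrak g$ with highest weight $(u-1)\bar\rho$. Its image $[u\bar\rho]$ in $\cF$ is non-zero because $u$ is prime to $m\kappa$. So it equals $\pm Y_u$ for a self-dual basis element $Y_u$. This is an instance of the Galois symmetry of \cite{cg}.

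\begin{lm}\label{log}
The series $\cL_u=\sum_{k\geq1}h(k,0)/k$ converges to a Hermitian operator on $\cF$, and $\exp\cL_u$ is multiplication by $Y_u^2$.
\end{lm}
\begin{proof}
Let $x\in\cA$ and $z_\alpha=\psi((\alpha,x))$. Neither $z_\alpha$ nor $z_\alpha^u$ equals $1$. The operator $\mathsf Sh(k,0)\mathsf S^{-1}=h(0,k)$ multiplies $[x]$ by $\sum_\alpha(z_\alpha^k-z_\alpha^{uk})$. Therefore
\begin{equation}\label{diag}
\mathsf S\cL_u\mathsf S^{-1}[x]=\sum_{\alpha\in\Phi}\big(\log|1-z_\alpha^u|-\log|1-z_\alpha|\big)[x].
\end{equation}
By Weyl's formula, $St_u^2=\prod_{\alpha\in\Phi}(1+e^\alpha+\dots+e^{(u-1)\alpha})$. Multiplication by this element, conjugated by $\mathsf S$, acts on $[x]$ by $\prod_\alpha(1-z_\alpha^u)/(1-z_\alpha)$, as required.
\end{proof}

Let $\sigma_u$ be the automorphism of $\Q(\ee(1/m\kappa))$ raising $\ee(1/m\kappa)$ to the power $u$. The formula for $St_u^2$ shows that
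\[(\dim_qY_u)^2=\sigma_u(\Theta)/\Theta.\]
This is an algebraic integer of norm one, hence a unit. Denote its logarithm by $\theta_u\geq0$.

\begin{lm}\label{perron}
The following statements hold.
\begin{enumerate}
\item Every $\omega_g\cL_u\omega_g^{-1}$ preserves every $\cF_\cC$.
\item The largest eigenvalue of $\cL_u$ is $\theta_u$, and $\cL_u\mathbf d_\cC=\theta_u\mathbf d_\cC$.
\item If $\theta_u=0$, then $\cL_u=0$.
\item If $\theta_u>0$, then $\theta_u$ is a simple eigenvalue on each $\cF_\cC$.
\end{enumerate}
\end{lm}
\begin{proof}
The element $Y_u^2$ contains the unit of the ring. If its dimension is one, it equals the unit, which proves (3). Statement (2) follows from (1) and the Perron--Frobenius theorem, applied to the non-negative symmetric matrix of $Y_u^2$. By the same theorem, for (4) we need only show that this matrix is irreducible on $\cF_\cC$.

First exclude $E_7$ at level $2$. Then (1) is clear from (\ref{Z}) and (\ref{weil}). Let $\mathcal R$ be the based subring generated by the summands of $Y_u^2$. It lies in the subring $\cF_0$ spanned by the basis elements with highest weight in $Q$. By Sawin's classification \cite{sawin}, a proper based subring of $\cF_0$ is spanned by elements of dimension one, unless $\ell=2$ and the type is $B$, $D$ or $E_7$. In types $B$ and $D$ at level $2$ all squared dimensions are integers \cite{nr}. So $\mathcal R\neq\cF_0$ would make the unit $(\dim_qY_u)^2$ a rational integer, and then $\theta_u=0$. Thus $\mathcal R=\cF_0$ when $\theta_u>0$. For $x,y\in\cC$, the product of $[y]$ with the dual of $[x]$ lies in $\cF_0$. Hence $[y]$ occurs in some $Y_u^{2k}[x]$, and (4) follows.

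For $E_7$ at level $2$, the weights $0,\varpi_6$ span a Fibonacci subcategory (see \cite{sawin}), which is modular. By M\"uger's theorem \cite{mug}, the category is the product of this subcategory and its centralizer. The latter has simple objects $0,\varpi_2,2\varpi_7$, of dimensions $1,\sqrt2,1$. Our three classes are the fibres of the projection to the second factor. Since $\dim_qY_u$ is a unit, the second component of $Y_u$ has dimension one. Therefore $Y_u^2$ lies in the Fibonacci factor, and generates it if $\theta_u>0$. This gives (4). Up to scalars, $\mathsf S$ and $\mathsf T$ are Galois conjugates of the modular matrices of the category, so they are Kronecker products. Consequently $\omega_g\cL_u\omega_g^{-1}$ acts only on the first factor, which gives (1).
\end{proof}

\section{An Eisenstein series}

We keep $u$ as above. For $f\in\Q\setminus\{0\}$ define an operator on $\cF$ by
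\begin{equation}\label{C}
C_u(f)[x]=\sum_{\alpha\in\Phi}\ \sum_{\substack{n\geq1,\ k\in\Z,\ nk=f\kappa_\alpha\\ n+uk\equiv\langle x,\alpha^\vee\rangle\ (\mathrm{mod}\ \kappa_\alpha)}}[x-n\alpha].
\end{equation}
For $f>0$ it counts, with signs, the real links with $n'=uk$. For $\tau=\tau_1+i\tau_2$ in the upper half-plane put
\[G_u(\tau)=2\tau_2\sum_{f\neq0}C_u(f)K_0(2\pi|f|\tau_2)\,\ee(f\tau_1),\]
where $K_0$ is the modified Bessel function. This series depends only on $u$ modulo $m\kappa$.

The next proposition connects the links with the Steinberg character.

\begin{pr}\label{eis}
The following statements hold.
\begin{enumerate}
\item Each $C_u(f)$ preserves each $\cF_\cC$, and its transpose is $C_u(-f)$.
\item If $\theta_u=0$, then all $C_u(f)$ vanish.
\item $G_u$ is bounded, and $G_u(it)\to\cL_u$ as $t\to0^+$.
\item For a fraction $a/c$ in lowest terms with $c\geq1$, the limit of $G_u(a/c+it)$ as $t\to0^+$ is a unitary conjugate of $\cL_u/c$.
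\end{enumerate}
\end{pr}
\begin{proof}
For $\mathrm{Re}\,s>1$ consider
\[\cE(\tau,s)=\sum_{(a,b)\neq(0,0)}h(a,b)\frac{\tau_2^s}{|a\tau+b|^{2s}}.\]
By (\ref{weil}),
\begin{equation}\label{modular}
\cE(g\tau,s)=\omega_g^{-1}\cE(\tau,s)\omega_g.
\end{equation}

Write $(a,b)=kv$ with $k\geq1$ and $v$ primitive, and collect the $v$ by their residues modulo $m\kappa$, up to sign. This expresses $\cE$ as a finite sum of the Eisenstein series attached to the cusps of $\Gamma(m\kappa)$. Up to entire scalar factors, their coefficients are the series $\sum_kh(kv)k^{-2s}$. These Eisenstein series continue meromorphically and have no poles on $\mathrm{Re}\,s=1/2$ (\cite{iw}, Chapter 6). By (\ref{weil}) and the proof of Lemma \ref{log}, the coefficients are regular at $s=1/2$, with values of the form $\omega_g\cL_u\omega_g^{-1}$. Thus $\cE(\tau)=\cE(\tau,1/2)$ is defined and Hermitian, and it is a linear combination of the operators $\omega_g\cL_u\omega_g^{-1}$.

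We claim that
\begin{equation}\label{fourier}
\tfrac14\sqrt{\tau_2}\,\cE(\tau)=\tau_2\,\mathsf S\cL_u\mathsf S^{-1}+G_u(\tau).
\end{equation}
The terms with $a=0$ contribute $2\sqrt{\tau_2}\,\mathsf S\cL_u\mathsf S^{-1}$ to $\cE(\tau)$. For $a=-n\neq0$ we use Poisson summation in the form
\[\sum_{b\in\Z}\frac{\ee(b\vartheta)}{|b-n\tau|^{2s}}=\sum_{\vartheta'\in\vartheta+\Z}\ee(n\vartheta'\tau_1)\int_{\mathbb R}\frac{\ee(t\vartheta')\,dt}{(t^2+n^2\tau_2^2)^s}.\]
Fix $x\in\cA$ and $\alpha\in\Phi$. Write $\vartheta'=k/\kappa_\alpha$ and $x_\alpha=\langle x,\alpha^\vee\rangle$, and take congruences modulo $\kappa_\alpha$. By (\ref{Z}), the term $Z(a,b)[x]$ produces $[x-n\alpha]$ for each $k$ with $n+uk\equiv x_\alpha$. The term $-Z(ua,ub)[x]$ produces $-[x-un\alpha]$ for each $k$ with $k+un\equiv x_\alpha$. By (\ref{skew}) this last vector equals $[x-k\alpha]$.

For $k\neq0$ the integral continues to $2K_0(2\pi|nk|\tau_2/\kappa_\alpha)$ at $s=1/2$. Exchanging $n$ and $k$ shows that the two terms contribute equally. Changing the signs of $\alpha,n,k$ shows that $n<0$ and $n>0$ contribute equally. Together these terms give $4G_u(\tau)[x]/\sqrt{\tau_2}$.

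By (\ref{skew}), the terms with $k=0$ multiply $[x]$ by
\[\frac{\sqrt\pi\,\Gamma(s-\frac12)}{\Gamma(s)}\,\tau_2^{1-s}\sum_\alpha\Big(\sum_{n\equiv u'x_\alpha}|n|^{1-2s}-\sum_{n\equiv x_\alpha}|n|^{1-2s}\Big).\]
For $j\not\equiv0$, Lerch's formula for the Hurwitz zeta function gives the expansion $\sum_{n\equiv j}|n|^{-z}=-z\log|1-\ee(j/\kappa_\alpha)|+O(z^2)$. Comparing with (\ref{diag}), we see that at $s=1/2$ these terms contribute $2\sqrt{\tau_2}\,\mathsf S\cL_u\mathsf S^{-1}$ once more. This proves (\ref{fourier}).

Statements (1) and (2) now follow from Lemma \ref{perron} and the uniqueness of Fourier coefficients.

The function $G_u$ decays exponentially as $\tau_2\to\infty$, so $\cE=O(\sqrt{\tau_2})$ on the standard fundamental domain. If $\tau_2\leq1$, then $\mathrm{Im}\,g\tau\leq1/\tau_2$ for all $g$. By (\ref{modular}) and (\ref{fourier}), $G_u$ is therefore bounded. The identity $\cE(it)=\mathsf S^{-1}\cE(i/t)\mathsf S$ gives the limit in (3). For (4), choose $g$ sending $a/c$ to infinity. Then $\mathrm{Im}\,g(a/c+it)=1/(c^2t)$, and the same two formulas apply.
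\end{proof}

\section{Blocks over $\widehat G$}

From now on $p$ is non-critical. For a weight $\lambda$ of level $\ell$ put
\[\varepsilon(\lambda)=(\lambda+\rho,\lambda+\rho)/2\kappa.\]
This function is invariant under the dot action, and $\varepsilon(\lambda-\delta)=\varepsilon(\lambda)-1$. We identify a dominant weight $\lambda$ of level $\ell$ with the pair $(x,\varepsilon)=(\bar\lambda+\bar\rho,\varepsilon(\lambda))$. The pairs that occur are those with $x\in\cA$ and $\varepsilon\in(x,x)/2\kappa+\Z$.

Put $C(f)=\sum_{j\geq1}C_{p^j}(f/p^j)$. This sum is finite, and it vanishes unless $f\in p\Z_{(p)}$. Let $C(f)_{yx}$ be the coefficient of $[y]$ in $C(f)[x]$.

\begin{lm}\label{entries}
Let $\lambda=(x,\varepsilon)$ and $\mu=(y,\varepsilon-f)$. If $f\leq0$, then $c(\lambda,\mu)=0$. If $f>0$, then
\[c(\lambda,\mu)=\begin{cases}C(f)_{yx}&\text{if }x\neq y,\\ C(f)_{xx}+v_p(|P/Q|)\,d(f)&\text{if }x=y.\end{cases}\]
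Moreover, for any $f$, if $C(f)_{yx}\neq0$ then $f\in((x,x)-(y,y))/2\kappa+\Z$.
\end{lm}
\begin{proof}
As $\beta$ runs over the positive real roots with finite part $\alpha$, the number $\langle\lambda+\rho,\beta^\vee\rangle$ runs once over the positive integers congruent to $\langle x,\alpha^\vee\rangle$ modulo $\kappa_\alpha$. If this number is $n+n'$, then $\varepsilon(\lambda-n\beta)=\varepsilon-nn'/\kappa_\alpha$. The finite part of the companion of $\lambda-n\beta$ and its sign are read off from $[x-n\alpha]$. Finally, $v_p(n')$ counts the $j\geq1$ with $p^j\mid n'$, and $v_p(|P/\kappa Q^\vee|)=v_p(|P/Q|)$. All claims now follow from Proposition \ref{sum} and (\ref{C}), using transposition for the last one when $f<0$.
\end{proof}

Define a graph on $\cA$ by drawing an arrow of length $f$ from $x$ to $y$ whenever $C(f)_{yx}\neq0$. By Proposition \ref{eis}(1), each arrow stays inside a class and has a reverse arrow of length $-f$.

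\begin{pr}\label{graph}
If $p$ is split, then the graph has no arrows. If $p$ is not split, then every class is connected, and the lengths of the closed paths at any vertex form the group $p\Z$.
\end{pr}
\begin{proof}
The prime $p$ is split exactly when $\sigma_p$ fixes $\Theta$. In that case $\theta_{p^j}=0$ for all $j$, and Proposition \ref{eis}(2) applies.

Suppose that $\theta_p>0$, and fix a class $\cC$. Consider the operator
\[G(\tau)=\sum_{j\geq1}p^{-j}G_{p^j}(p^j\tau)=2\tau_2\sum_{f\neq0}C(f)K_0(2\pi|f|\tau_2)\,\ee(f\tau_1)\]
on $\cF_\cC$. There are only finitely many distinct functions $G_{p^j}$, and they are bounded, so limits may be taken term by term in $j$. In particular,
\[\lim_{t\to0^+}G(it)=\cL:=\sum_{j\geq1}p^{-j}\cL_{p^j}.\]
By Lemma \ref{perron}(2), the largest eigenvalue of $\cL$ is $\theta=\sum_jp^{-j}\theta_{p^j}$. Each $\theta_{p^j}-\cL_{p^j}$ is positive semidefinite, so an eigenvector for $\theta$ is an eigenvector of $\cL_p$ for $\theta_p$. By Lemma \ref{perron}(4) it is a multiple of $\mathbf d_\cC$. If $\cC$ were disconnected, the restrictions of $\mathbf d_\cC$ to the components would be independent eigenvectors for $\theta$. Hence $\cC$ is connected.

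By Lemma \ref{entries}, the lengths of closed paths form a subgroup of $\Z\cap p\Z_{(p)}=p\Z$. Suppose that it lies in $pc\Z$ for some $c\geq2$. Then there is a function $\varphi:\cC\to\Q$ such that every arrow from $x$ to $y$ has length in $\varphi(y)-\varphi(x)+pc\Z$. Let $\Omega$ be the diagonal matrix with entries $\ee(\varphi(x)/pc)$. We obtain
\[G(\tau+1/pc)=\Omega\,G(\tau)\,\Omega^{-1}.\]
Put $\tau=it$ and let $t\to0^+$. The limit of the right side has eigenvalue $\theta$. By Proposition \ref{eis}(4), all eigenvalues of the limit of the left side are at most $\sum_jp^{-j}\theta_{p^j}/c_j$, where $c_j$ is the denominator of $p^{j-1}/c$. Since $c_1=c\geq2$ and $\theta_p>0$, this sum is smaller than $\theta$, a contradiction.
\end{proof}

We can now assemble the blocks.

\begin{proof}[Proof of Theorem \ref{main}]
We use Lemmas \ref{numerical} and \ref{entries}. If $p$ divides $|P/Q|$, then $c(\lambda,\lambda-\delta)\neq0$, because $C(1)=0$. So for every non-critical $p$ the blocks are generated by translations by $D$ and by the moves $(x,\varepsilon)\mapsto(y,\varepsilon-f)$ along the arrows of the graph. Statement (1) follows from Proposition \ref{graph}.

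Suppose that $p$ is not split, and let $\lambda=(x,\varepsilon)$ with $x\in\cC$. If $D\neq0$, then by Proposition \ref{graph} the block $B(\lambda)$ consists of all $(y,\varepsilon')$ with $y\in\cC$. If $D=0$, it consists of those that also satisfy $\varepsilon'-\varepsilon\in p\Z_{(p)}$. Indeed, for a given $y$ these values $\varepsilon'$ form a single coset of $p\Z$. It remains to check that
\[\{\mu\in\lambda+\widehat Q\mid\varepsilon(\mu)-\varepsilon(\lambda)\in p\Z_{(p)}\}=W.\lambda+p\widehat Q.\]
A translation by $p\widehat Q$ changes $\varepsilon$ by an element of $\frac{p}{m\kappa}\Z$, so the right side lies in the left. Since $\kappa Q^\vee+pQ=Q$, every $\mu\in\lambda+\widehat Q$ differs from an element of the right side by some $k\delta$. This gives the stated form of the block when $D\neq0$. If $\mu$ lies in the left side, then $p\mid k$, which completes the case $D=0$.
\end{proof}

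\begin{cor}\label{irreducible}
For non-critical $p$ the following conditions are equivalent.
\begin{enumerate}
\item Some Weyl module of level $\ell$ is irreducible.
\item All Weyl modules of level $\ell$ are irreducible.
\item $p$ is split and does not divide $|P/Q|$.
\end{enumerate}
\end{cor}
\begin{proof}
Under (3) every $J(\lambda)$ vanishes, which gives (2) and hence (1). If $p$ divides $|P/Q|$, then $c(\lambda,\lambda-\delta)\neq0$ for every $\lambda$, so (1) fails.

Suppose that $p$ is not split and does not divide $|P/Q|$. By Proposition \ref{graph}, for every $x\in\cA$ there is $f\neq0$ with $C(f)[x]\neq0$. Let $q$ be a large prime with $q\equiv-1\pmod{m\kappa}$. When $f$ is replaced by $-qf$, each pair $(n,k)$ in (\ref{C}) is replaced by the two pairs $(n,-qk)$ and $(qn,-k)$. These are congruent to $(n,k)$ and $(-n,-k)$. Replacing $\alpha$ by $-\alpha$ in the second, we get $C(-qf)=2C(f)$. So we may assume that $f>0$, and then $J(\lambda)\neq0$ for every $\lambda=(x,\varepsilon)$.
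\end{proof}

For the primes dividing $m\kappa$ the Steinberg character can vanish in the fusion ring, and Lemma \ref{log} is no longer available. A closed description of the blocks for these primes remains open.

\begin{thebibliography}{99}
\bibitem{and} H. H. Andersen, \emph{The strong linkage principle}, J. Reine Angew. Math. 315 (1980).
\bibitem{ak} H. H. Andersen, U. Kulkarni, \emph{Sum formulas for reductive algebraic groups}, Adv. Math. 217 (2008).
\bibitem{bak} B. Bakalov, A. Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, AMS, 2001.
\bibitem{bk} J. Brundan, A. Kleshchev, \emph{Cartan determinants and Shapovalov forms}, Math. Ann. 324 (2002).
\bibitem{cj} V. Chari, N. Jing, \emph{Realization of level one representations of $U_q(\hat{\mathfrak g})$ at a root of unity}, Duke Math. J. 108 (2001).
\bibitem{cg} A. Coste, T. Gannon, \emph{Remarks on Galois symmetry in rational conformal field theories}, Phys. Lett. B 323 (1994).
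\bibitem{dkk} C. De Concini, V. Kac, D. Kazhdan, \emph{Boson-fermion correspondence over $\Z$}, in: Infinite-dimensional Lie algebras and groups, World Scientific, 1989.
\bibitem{dgk} V. Deodhar, O. Gabber, V. Kac, \emph{Structure of some categories of representations of infinite-dimensional Lie algebras}, Adv. Math. 45 (1982).
\bibitem{dl} G. Dhillon, I. Losev, \emph{Harish-Chandra center for affine Kac--Moody algebras in positive characteristic}, preprint.
\bibitem{don} S. Donkin, \emph{The blocks of a semisimple algebraic group}, J. Algebra 67 (1980).
\bibitem{doty} S. Doty, \emph{The strong linkage principle}, Amer. J. Math. 111 (1989).
\bibitem{gar} H. Garland, \emph{The arithmetic theory of loop algebras}, J. Algebra 53 (1978).
\bibitem{gkz} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., AMS, 2002.
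\bibitem{jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., AMS, 2003.
\bibitem{kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem{kk} V. Kac, D. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979).
\bibitem{kas89} M. Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{kas91} M. Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).
\bibitem{kato} S. Kato, \emph{Frobenius splitting of thick flag manifolds of Kac--Moody algebras}, Int. Math. Res. Not. (2020).
\bibitem{kempf} G. Kempf, \emph{The Grothendieck--Cousin complex of an induced representation}, Adv. Math. 29 (1978).
\bibitem{kum} S. Kumar, \emph{Bernstein--Gelfand--Gelfand resolution for arbitrary Kac--Moody algebras}, Math. Ann. 286 (1990).
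\bibitem{lai} C.-J. Lai, \emph{On Weyl modules over affine Lie algebras in prime characteristic}, arXiv:1310.3696.
\bibitem{mz} F. Marko, A. N. Zubkov, \emph{Blocks for general linear supergroup $GL(m|n)$}, arXiv:1507.05027.
\bibitem{mat88} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).
\bibitem{mat89} O. Mathieu, \emph{Construction d'un groupe de Kac--Moody et applications}, Compositio Math. 69 (1989).
\bibitem{mat96} O. Mathieu, \emph{On some modular representations of affine Kac--Moody algebras at the critical level}, Compositio Math. 102 (1996).
\bibitem{mit} D. Mitzman, \emph{Integral bases for affine Lie algebras and their universal enveloping algebras}, Contemp. Math. 40, AMS, 1985.
\bibitem{mug} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. 87 (2003).
\bibitem{nr} D. Naidu, E. Rowell, \emph{A finiteness property for braided fusion categories}, Algebr. Represent. Theory 14 (2011).
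\bibitem{sawin} S. Sawin, \emph{Closed subsets of the Weyl alcove and TQFTs}, Pacific J. Math. 228 (2006).
\bibitem{tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\end{thebibliography}
\end{document}
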